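\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\lp}{\langle}
\newcommand{\rp}{\rangle}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{\bf An obstruction to nonnegative Ricci curvature on simply connected vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the product of $\R^2$ and a closed simply connected manifold $M$ need not admit a complete metric of nonnegative Ricci curvature. More precisely, if $M$ is spin and such a metric exists, then $|\hat A(M)|$ is bounded in terms of $\dim M$. This answers a question of Belegradek and Wei on obstructions in the simply connected case.
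\end{abstract}

\section{Introduction}

Let $M$ be a closed manifold. By the splitting theorem of J.~Cheeger and D.~Gromoll, every complete metric with $\Ric\ge 0$ on $M\times\R$ is a Riemannian product. For $p\ge 2$ the manifold $M\times\R^p$ has only one end, and this rigidity disappears. G.~Wei~\cite{Wei} found complete metrics with $\Ric>0$ on $M\times\R^p$ when $M$ is a nilmanifold and $p$ is large. I.~Belegradek and Wei~\cite{BW} did the same with $M$ replaced by any vector bundle over a base from a wide class, which includes all closed manifolds with $\Ric\ge0$.

Much less is known for small $p$. There are restrictions due to M.~Anderson~\cite{And} and, for metrics of sublinear diameter growth, to D.~Navarro, J.~Pan and X.~Zhu~\cite{NPZ}, but they all require an infinite fundamental group. Belegradek and Wei asked for obstructions when $p$ is small, and pointed out that none was available in the simply connected case. In this paper we find what is, to our knowledge, the first one.

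\begin{thm}\label{main}
For each $n$ there is a constant $C(n)$ with the following property. If $M$ is a closed simply connected spin $n$-manifold and $M\times\R^2$ admits a complete metric with $\Ric\ge0$, then $|\hat A(M)|\le C(n)$.
\end{thm}

\begin{cor}\label{cor}
There are infinitely many closed manifolds $M$ homotopy equivalent to $\mathbb{HP}^2$ such that $M\times\R^2$ has no complete metric with $\Ric\ge0$, while $M\times\R^p$ has a complete metric with $\Ric>0$ for every $p\ge9$.
\end{cor}

Nothing is assumed about volume growth, diameter growth, collapsing or sectional curvature. The obstruction depends only on the end, and Theorem~\ref{main} is the case $Y=M\times S^1$ of the following.

\begin{thm}\label{end}
Let $N$ be the interior of a compact connected $m$-manifold with connected spin boundary $Y$. Suppose that $H^1(N;\Z)=0$ and that $H^1(Y;\Z)$ is infinite cyclic with generator $\theta$. If $N$ admits a complete metric with $\Ric\ge0$, then the integer
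\[\hat a=\lp\hat A(Y)\,\theta,[Y]\rp\]
satisfies $|\hat a|\le C(m)$.
\end{thm}

The model for these results is the bound of M.~Gromov and S.~Gallot~\cite{Gro,Gal} on the $\hat A$-genus of a closed spin manifold in terms of its diameter and a lower Ricci bound; see also~\cite{CGH}. Theorem~\ref{main} fails if $\Ric\ge0$ is replaced by positive scalar curvature (Example~\ref{psc}). The product metric on $K3\times\R^2$ shows that $\hat A(M)$ need not vanish.

On a large annulus in $N$, the method of Gromov and Gallot bounds $\hat a$ by the size of a $1$-form representing $\theta$. This size is not controlled. The circle at infinity may be very short, and the annulus may have extra first cohomology, in which $\theta$ is a large combination of small classes. We deal with short loops by Freiman's theorem. If $\hat a$ is large, this yields extra classes that survive over many scales. We then show that two independent classes cannot survive together for long. Indeed, the limit spaces at those scales would have dimension at least three, by a theorem of E.~Bru\`e and Q.~Deng~\cite{BD}. This forces almost cubic volume growth, which in turn forces $\hat a=0$. The extra classes therefore fit together along the whole end, contradicting $H^1(Y;\Z)=\Z$.

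The proof uses compactness and gives no explicit value of $C(n)$. It does not decide whether $K3\times\R^2$ admits a complete metric with $\Ric>0$, which is a case of another question raised in~\cite{BW}.

The paper is organized as follows. Sections~\ref{layers}--\ref{callias} set up the geometry of the end and the index theory. Sections~\ref{count}--\ref{short} treat a single scale, and Sections~\ref{vol1}--\ref{vol2} concern volume growth. Theorem~\ref{end} is proved in Section~\ref{long}, and examples are given in Section~\ref{examples}.

\section{Cutting the end into layers}\label{layers}

Let $N$ be as in Theorem~\ref{end}, with a complete metric $g$ of $\Ric\ge0$. We take $m$ even, since otherwise $\hat a=0$. Fix $o\in N$ and write $r=d(o,\cdot)$ and $V(t)=\vol B(o,t)$. Fix an open collar $\cE=Y\times(0,\infty)$ with compact complement. We view $\theta$ as a class on $\cE$, and let $\tilde\cE$ be the corresponding infinite cyclic cover.

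Constants $c,C$ depend only on $m$ and on the parameters in the statement at hand, never on $N$. In contrast, the meaning of ``for all large $j$'' and ``far out'' may depend on $(N,g,o)$.

To treat all scales alike we use the metric $\bar g=r^{-2}g$ on $N\setminus\{o\}$, with distance $\bar d$ and balls $\bar B$. The function $\log r$ is $1$-Lipschitz for $\bar d$. Volumes always refer to $g$. Applying Bishop--Gromov to chains of small balls gives the following, in $\cE$ and in each of its covers.
\begin{itemize}
\item[(D)] Given $t,\epsilon>0$, if $x$ is far out, then $\bar B(x,t)$ is covered by $C(t,\epsilon)$ balls of $\bar g$-radius $\epsilon$. The volumes of any two such balls centered in $\bar B(x,t)$ have ratio at most $C(t,\epsilon)$.
\end{itemize}
Recall also that the first homology of a ball of radius $\rho$ is generated by loops of length less than $3\rho$.

For $j\in\Z$ let $E_j$ be the unbounded component of $\{r>e^j\}$, and put
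\[S_j=\partial E_j,\qquad A_j=\{\bar d(\cdot,S_j)<\tfrac14\},\qquad D_j=\overline{E_j}\setminus E_{j+1}.\]
The set $N\setminus E_j$ is compact and connected. As $H^1(N;\Z)=0$, the Mayer--Vietoris sequence shows that $S_j$ is connected. Each point of $D_j$ is joined to $S_j$ within $D_j$ by part of a segment from $o$, so $D_j$ is connected too. Since $S_j$ is connected and lies in $\{r=e^j\}$, its $\bar g$-diameter is at most $C$.

Let $U\subset\cE$ be an open set containing $S_j$. Approximate $N\setminus E_j$ by a smooth compact domain with boundary $\Sigma\subset U$, and set
\[\xi(\alpha)=\lp\hat A(\Sigma)\,\alpha,[\Sigma]\rp,\qquad\alpha\in H^1(U;\R).\]
This does not depend on the approximation, and it is the same for $j$ and $j+1$ if $U\supset D_j$. For integral $\alpha$ it is the $\hat A$-genus of a spin hypersurface of $\Sigma$, hence an integer. The projection $\Sigma\to Y$ has degree one, so
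\begin{equation}\label{onto}
\xi(\theta)=\hat a,\qquad\text{and}\qquad\theta\colon H_1(U;\Z)\to\Z\ \text{ is onto.}
\end{equation}

\begin{lem}\label{finger}
For each $\epsilon>0$ there is $t_0=t_0(m,\epsilon)$ such that if $D_j$ has $\bar g$-diameter greater than $t_0$, then some $S_i$ with $i>j$ has $\bar g$-diameter less than $\epsilon$.
\end{lem}

\begin{proof}
Take a sequence of counterexamples in which the diameter of $D_j$ tends to infinity. Since $D_j$ is connected, Bishop--Gromov gives points $x\in D_j$ with $\Lambda=r(x)e^{-j}\to\infty$. Let $i$ be an integer nearest to $j+\frac12\log\Lambda$, multiply distances by $e^{-i}$, and pass to a limit.

The segment from $o$ to $x$ avoids $E_{j+1}$. Every path from it to $E_{j+1}$ crosses $S_{j+1}$, which converges to $o$. So this segment and a ray from $o$ converge to the negative and positive halves of a line $\gamma$, and the limit splits off $\gamma$ isometrically~\cite{CC1}. For the same reason, any limit $y$ of points of $S_i$ satisfies $d(y,\gamma(0))=1$ and $d(y,\gamma(-1))=2$. In a product this forces $y=\gamma(1)$. Thus $S_i$ converges to a point, a contradiction.
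\end{proof}

\section{Callias operators on bands}\label{callias}

Let $W$ be a compact spin Riemannian $m$-manifold with boundary $\partial_-W\sqcup\partial_+W$, and let $\eta$ be a closed $1$-form on $W$ with integer periods. Attach cylindrical ends to get a complete manifold $\hat W$, and extend $\eta$ to a closed form that is translation invariant near infinity. For $L\ge1$ put $Z=\hat W\times\R/L\Z$, with coordinate $y$ on the circle. Let $\mathcal D$ be the Dirac operator of $Z$ twisted by a Hermitian line bundle of curvature $2\pi i\,\eta\wedge dy/L$.

Let $f$ be a Lipschitz function on $\hat W$ equal to $\pm\lambda$ on the end attached to $\partial_\pm W$, where $\lambda>0$. By the Callias index theorem~\cite{Ang}, $\mathcal D+if$ is Fredholm, and up to sign its index is that of the twisted Dirac operator on $\partial_+W\times\R/L\Z$, namely $\lp\hat A(\partial_+W)[\eta],[\partial_+W]\rp$. Hence for one choice of $\varepsilon=\pm1$ the $L^2$-kernel $\mathcal K$ of $\mathcal D+i\varepsilon f$ satisfies
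\begin{equation}\label{index}
\dim\mathcal K\ge\big|\lp\hat A(\partial_+W)[\eta],[\partial_+W]\rp\big|.
\end{equation}
Let $J(v)$ be $i\varepsilon$ times Clifford multiplication by $v$. It is Hermitian, and $J(v)^2=|v|^2$. For $\psi\in\mathcal K$ the Lichnerowicz formula gives
\begin{equation}\label{lich}
\nabla^*\nabla\psi+\big(\mathcal R+f^2+J(df)\big)\psi=0,\qquad
\mathcal R\ge\tfrac14\operatorname{scal}-2\pi|\eta|/L.
\end{equation}

\section{Counting spinors on one layer}\label{count}

Let $v_j$ be the infimum of the volumes of balls of $\bar g$-radius $10^{-3}$ in $\tilde\cE$ centered over $A_j$. Note that $v_j\ge c\vol A_j$. The next proof combines a potential of the kind used for band widths~\cite{Zei} with P.~Li's way of counting sections~\cite{Li}.

\begin{lem}\label{local}
Let $j$ be large, and let $\alpha\in H^1(A_j;\Z)$ be represented by a map $A_j\to\R/\Z$ that is locally $L$-Lipschitz for $\bar g$, where $L\ge1$. Then
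\[|\xi(\alpha)|\le CL\,\vol(A_j)/v_j.\]
In particular $|\xi(\alpha)|\le CL$.
\end{lem}

\begin{proof}
Scale $g$ so that $r=100$ on $S_j$. Let $s$ be the signed $g$-distance to $S_j$, positive on $E_j$. Choose a smooth compact band containing $\{|s|\le7\}$ and contained in $\{|s|<8\}\subset A_j$. On it, represent $\alpha$ by a smooth closed form $\eta$ with $|\eta|\le CL$. Let $W$ be the preimage of the band in the $Q$-fold cyclic cover of $\cE$. We take $Q$ so large that the balls defining $v_j$ embed in this cover.

Let $f$ be $2\tan s$ truncated at $\pm\lambda$, with $f=\pm\lambda$ where $\pm s\ge\pi/2$. By (\ref{index}), $\dim\mathcal K\ge Q|\xi(\alpha)|$. We have $f^2-|df|\ge f^2/2-2$, and $\mathcal R\ge-C$ over $W$. For large $\lambda$ it follows that
\[\mathcal R+f^2+J(df)\ge f^2/2-C\quad\text{on all of }Z.\]
Integrating (\ref{lich}) against $\psi\in\mathcal K$ gives $\int f^2|\psi|^2\le C\int|\psi|^2$. So for large $\lambda$, at least half of $\int|\psi|^2$ comes from $Z_0=\{|s|<\pi/2\}$.

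Equation (\ref{lich}) also gives $\Delta|\psi|^2\ge-C|\psi|^2$. Since $\Ric\ge0$ over $W$, the mean value inequality~\cite{SC} on balls of radius $2$ yields $|\psi(z)|^2\le C\|\psi\|_{L^2}^2/v_j$ for $z\in Z_0$. Evaluation at $z$ has rank at most $2^{m/2}$, so an orthonormal basis $\psi_k$ of $\mathcal K$ satisfies $\sum|\psi_k|^2\le C/v_j$ on $Z_0$. Integrating over $Z_0$, we get
\[\tfrac12\dim\mathcal K\le C\vol(Z_0)/v_j\le CQL\vol(A_j)/v_j.\qedhere\]
\end{proof}

\section{Short loops}\label{short}

We use Freiman's theorem in the following form~\cite[Theorem 1.2]{Bil}: a finite set $P\subset\Z$ with $|P+P|\le K|P|$ lies in a $2$-proper generalized arithmetic progression of rank at most $C(K)$ and size at most $C(K)|P|$. If $0\in P$, we measure coordinates in the progression from $0$. This gives integers $k_i$ and $n_i\ge1$, and maps $\alpha_i\colon P\to\Z$, such that
\begin{equation}\label{freiman}
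k=\sum_ik_i\alpha_i(k)\ \ (k\in P),\qquad|\alpha_i|\le n_i,\qquad\prod_in_i\le C(K)|P|.
\end{equation}
By $2$-properness each $\alpha_i$ is \emph{additive}: $\alpha_i(k+l)=\alpha_i(k)+\alpha_i(l)$ whenever $k,l,k+l\in P$. For an earlier use of approximate groups under Ricci bounds, see~\cite{BGT}.

\begin{prop}\label{div}
For each $t\ge1$ there are $\epsilon=\epsilon(m,t)\in(0,\frac14)$ and a positive integer $\mu=\mu(m,t)$ with the following property. If $\hat a\ne0$, $j$ is large and $x\in S_j$, then $\hat a$ divides $\mu\,\theta(\gamma)$ for every loop $\gamma$ of $\bar g$-length at most $\epsilon$ that meets $\bar B(x,t)$.
\end{prop}

\begin{proof}
Increase $t$ so that $A_j\subset\bar B(x,t)$. Let $x_k$, $k\in\Z$, be the lifts of $x$ to $\tilde\cE$, indexed by the deck group. Put $P_s=\{k:\bar d(x_0,x_k)<s\}$ and $P=P_{6t}$.

A ball of radius $s/2$ contains at most $|P_s|$ of the points $x_k$, so (D) gives $|P_{12t}|\le C|P_{10^{-4}}|$. In particular $|P+P|\le C|P|$. The ball $\bar B(x_0,10^{-3})$ covers $\bar B(x,10^{-4})$ at least $|P_{10^{-4}}|$ times, so (D) also gives
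\begin{equation}\label{vj}
v_j\ge c|P|\vol A_j.
\end{equation}

Next we turn additive maps into cohomology classes. Let $\chi_k=\max\{0,3t-\bar d(\cdot,x_k)\}$. If $\chi_k$ and $\chi_l$ are positive at the same point, then $k-l\in P$. Over $\bar B(x,t)$ we have $\sum\chi_k\ge|P_t|\ge c|P|$, and at most $|P|$ terms are nonzero at each point. Thus the functions $\phi_k=\chi_k/\sum\chi_l$ satisfy $\sum|d\phi_k|_{\bar g}\le C$. For an additive $\alpha\colon P\to\Z$ define
\[u_\alpha(z)=\sum_k\alpha(k-l)\phi_k(z)\mod\Z,\qquad\text{where }\chi_l(z)>0.\]
By additivity this is independent of $l$. It is invariant under deck transformations, so it descends to a map $\bar B(x,t)\to\R/\Z$, which is locally $C\max|\alpha|$-Lipschitz. Its class $[\alpha]$ depends linearly on $\alpha$, and the inclusion $P\to\Z$ gives $\theta$.

Apply this to the maps in (\ref{freiman}), and put $\xi_i=\xi([\alpha_i])\in\Z$. Lemma~\ref{local} and (\ref{vj}) give an integer $C_1=C_1(m,t)\ge4$ such that
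\[\hat a=\sum_ik_i\xi_i,\qquad|\xi_i|\le\frac{Cn_i}{|P|}\le\frac{C_1}{\prod_{l\ne i}n_l}.\]
Take $\epsilon=1/(C_1+1)$, and suppose $k=\theta(\gamma)\ne0$. Iterating $\gamma$ shows that $k,2k,\dots,(C_1+1)k\in P$. If $\alpha_i(k)\ne0$, additivity gives $n_i>C_1$. Then $\xi_l=0$ for all $l\ne i$, and so $\xi_i\neq0$. Hence there is exactly one such $i$, and for it $k=k_i\alpha_i(k)$ and $\hat a=k_i\xi_i$. As $|\xi_i|\le C_1$, we can take $\mu=C_1!$.
\end{proof}

\section{Volume growth I: the index}\label{vol1}

We need the standard estimates for the heat kernel $H_t$ of a complete $m$-manifold with $\Ric\ge0$; see~\cite{LY} and the summary in~\cite[Section 2]{AHPT}. With $d=d(x,z)$ they read
\begin{equation}\label{heat}
H_t(x,z)\ge\frac{c\,e^{-d^2/3t}}{\vol B(z,\sqrt t)},\qquad
H_t+\sqrt t\,|\nabla H_t|+t|\Delta H_t|\le C\Gamma_t,\quad
\Gamma_t:=\frac{e^{-d^2/5t}}{\vol B(z,\sqrt t)}.
\end{equation}
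Put $\gamma=1+\frac1{m+1}$, and fix $\sigma=\sigma(m)>0$ with $\gamma(1-3\sigma)>1$.

\begin{prop}\label{hardy}
For each $K\ge1$ there is $\Lambda=\Lambda(m,K)$ with the following property. If $\{r>R/2\}\subset\cE$ and
\begin{equation}\label{growth}
V(t')\ge K^{-1}(t'/t)^{3-\sigma}V(t)\qquad\text{for }R\le t\le t'\le\Lambda R,
\end{equation}
then $\hat a=0$.
\end{prop}

\begin{proof}
Scale so that $R=1$. The constants below do not depend on $\Lambda$. Set
\[G=V(1)\int_0^{\Lambda^2}t^\sigma H_t(o,\cdot)\,dt.\]
For $1\le r\le\Lambda$, split the integral at $t=r^2$ and use (\ref{heat}) and (\ref{growth}). This shows that $G$ is comparable to $r^{2+2\sigma}V(1)/V(r)$. Hence $G\ge c$ for $1\le r\le2$, and $G\le Cr^{3\sigma-1}$. Integrating by parts in $t$,
\[\frac{-\Delta G}{V(1)}=\sigma\int_0^{\Lambda^2}t^{\sigma-1}H_t\,dt-\Lambda^{2\sigma}H_{\Lambda^2}
\ge\big(c-C(r/\Lambda)^{3-3\sigma}\big)\frac{r^{2\sigma}}{V(r)}.\]
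So there are $c_1,c_2>0$ such that $X=-\nabla\log G$ satisfies
\begin{equation}\label{divX}
\dv X\ge|X|^2+4c_1r^{-2}\qquad\text{for }1\le r\le c_2\Lambda.
\end{equation}

We now choose the potential. Take $\kappa$ with $\kappa G^\gamma\ge m+1$ on $\{1\le r\le2\}$. As $\gamma(1-3\sigma)>1$, there is $R_1>2$ with $\kappa G^\gamma/R_1<c_1r^{-2}$ on $\{R_1\le r\le2R_1\}$. Let $\phi(r)$ be $-\kappa/(r-1)$ on $(1,2]$ and $-\kappa$ on $[2,R_1]$, and let it rise linearly to $0$ on $[R_1,2R_1]$. Let $F$ solve
\[F'=\tfrac12c_1r^{-2}+F^2,\qquad F(2R_1)=0.\]
It blows up at a finite radius $R_2$. The numbers $\kappa,R_1,R_2$ depend only on $m$ and $K$, and we take $\Lambda$ with $c_2\Lambda>R_2$. Put
\[f=G^\gamma\phi(r)\ \text{ for }1<r\le2R_1,\qquad f=F(r)\ \text{ for }2R_1\le r<R_2,\]
truncate at $\pm\lambda$, and extend by these constants.

Apply Section~\ref{callias} to a smooth band $W$ between $\{1\le r\le R_2\}$ and $\{\frac12<r<2R_2\}$, with $\eta$ representing $\theta$. Take $L$ so large that $\mathcal R\ge-c_1r^{-2}$ over $W$. Extend $X$ to a compactly supported field on $\hat W$. For $\psi\in\mathcal K$, equation (\ref{lich}) shows that
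\[I=|\nabla\psi|^2+\lp(\mathcal R+f^2+J(df))\psi,\psi\rp+\tfrac12\dv(|\psi|^2X)\]
has integral zero. We claim that $I>0$ almost everywhere on $\{\psi\ne0\}$. Then $\mathcal K=0$, and $\hat a=0$ by (\ref{index}).

Where $|f|=\lambda$, the claim holds once $\lambda$ is large. Elsewhere, completing the square and using (\ref{divX}) gives
\begin{equation}\label{I}
I\ge\big|\nabla\psi+\tfrac12X\otimes\psi\big|^2+\big(c_1r^{-2}+\tfrac14|X|^2+f^2\big)|\psi|^2+\lp J(df)\psi,\psi\rp.
\end{equation}
For $r\ge2R_1$ the claim follows from the equation for $F$. For $r<2R_1$ we use the first term of (\ref{I}). Since $\dim Z=m+1$ and $\mathcal D\psi=-i\varepsilon f\psi$, Clifford contraction and Cauchy--Schwarz give
\[(m+1)\big|\nabla\psi+\tfrac12X\otimes\psi\big|^2\ge\big|f\psi+\tfrac12J(X)\psi\big|^2\ge f^2|\psi|^2+f\lp J(X)\psi,\psi\rp.\]
Now $df+\frac1{m+1}fX=G^\gamma d\phi-fX$, and $|fX|\le f^2+\frac14|X|^2$. Therefore
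\[I\ge\Big(c_1r^{-2}+\frac{f^2}{m+1}-G^\gamma|d\phi|\Big)|\psi|^2,\]
and the bracket is positive by the choice of $\kappa$ and $R_1$.
\end{proof}

\section{Volume growth II: the dimension}\label{vol2}

In this section the manifolds are arbitrary complete $m$-manifolds with $\Ric\ge0$. Let $\mathcal X$ be the compact metrizable space of their pointed measured Gromov--Hausdorff limits, with measures normalized on the unit ball. Each $X\in\mathcal X$ has a \emph{dimension} $l$: at almost every point its tangent cone is $\R^l$ with Lebesgue measure~\cite{CC2,CN}.

Z.~Ye~\cite{Ye} showed that the volume growth bounds the dimension of some asymptotic cone, provided all asymptotic cones are metric cones. We need such a comparison on long finite ranges of scales and without that proviso. As in J.~Ge's work on volume growth~\cite{Ge}, we read off the volume from the entropy of the heat kernel.

\begin{prop}\label{dim}
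Let $(N_i,g_i,o_i)$ be complete $m$-manifolds with $\Ric\ge0$, and let $R_i'/R_i\to\infty$. Suppose that every subsequential limit of $(N_i,t_i^{-2}g_i,o_i)$ with $t_i\in[R_i,R_i']$ has dimension at least $k$. Then
\[\liminf_{i\to\infty}\frac{\log\big(V(R_i')/V(R_i)\big)}{\log(R_i'/R_i)}\ge k.\]
\end{prop}

\begin{proof}
We mostly omit $i$. Write $H_T(o,\cdot)=e^{-h}$ and $A=2T\nabla^2h$, and let $\E$ denote integration against $e^{-h}$. Let $[\,\cdot\,]$ denote the mean over $T\in[R_i^2,R_i'^2]$ with respect to $dT/T$.

\smallskip\noindent\emph{Step 1: entropy.}
Put $\mathcal S(T)=\E h$ and $\nu=2T\mathcal S'=2T\,\E|\nabla h|^2=\E\tr A$. By (\ref{heat}), $\mathcal S=\log V(\sqrt T)+O(1)$, so the quotient in the statement is $[\nu]+o(1)$. The Li--Yau inequality gives $0\le\nu\le m$. L.~Ni's entropy formula for the heat kernel~\cite{Ni} reads
\[T\nu'=\nu-\E|A|^2-4T^2\,\E\Ric(\nabla h,\nabla h).\]
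Averaging, we obtain
\begin{equation}\label{step1}
[\nu]\ge[\E|A|^2]+o(1).
\end{equation}

\noindent\emph{Step 2: a test tensor.}
Fix a small $\delta>0$. Put $\tau=\delta T$, $\rho(x)=H_\tau(x,x)$ and $\kappa=-2\tau\,\partial_\tau\log\rho$. For fixed $x$ and $0<s\le\tau/2$ let
\[u=H_s(x,\cdot),\qquad v=H_{\tau-s}(x,\cdot),\qquad\Phi(s)=\int u\lp\nabla h,\nabla v\rp.\]
Then $2\Phi(0+)=\lp\nabla h,\nabla\rho\rp(x)$ and $2\Phi(\tau/2)=-\int H_{\tau/2}(x,\cdot)^2\Delta h$. Moreover,
\begin{align*}
\Phi'&=\int\Delta u\lp\nabla h,\nabla v\rp+\Delta v\lp\nabla h,\nabla u\rp+u\,\Delta v\,\Delta h\\
&=\int-2\nabla^2h(\nabla u,\nabla v)+\big(\lp\nabla u,\nabla v\rp+u\Delta v\big)\Delta h.
\end{align*}
For the second line, integrate the divergence of $\lp\nabla h,\nabla u\rp\nabla v+\lp\nabla h,\nabla v\rp\nabla u-\lp\nabla u,\nabla v\rp\nabla h$. The integrations by parts are justified by the Gaussian bounds, the finiteness of $\E|A|^2$ for almost every $T$, and the estimate $\sqrt T|\nabla h|\le C(1+r/\sqrt T)$ of~\cite{Kot}. It follows that
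\[\lp\nabla h,\nabla\log\rho\rp(x)=\int\lp P_x-q_xg,\nabla^2h\rp,\]
where
\begin{gather*}
P_x=\frac2{\rho(x)}\int_0^{\tau/2}(du\otimes dv+dv\otimes du)\,ds,\\
q_x=\frac1{\rho(x)}\Big(H_{\tau/2}(x,\cdot)^2+2\int_0^{\tau/2}\big(\lp\nabla u,\nabla v\rp+u\Delta v\big)\,ds\Big).
\end{gather*}
Let $P(z)$ and $q(z)$ be the integrals of $P_x(z)$ and $q_x(z)$ against $e^{h(z)-h(x)}dx$, and put $\Pi=P+(1-q)g$. Since $\partial_Te^{-h}=\Delta e^{-h}$, Fubini's theorem gives
\[2T\frac d{dT}\big(\mathcal S+\E\log\rho\big)=\nu+2T\,\E\lp\nabla h,\nabla\log\rho\rp-\E\kappa=\E\big(\lp\Pi,A\rp-\kappa\big).\]
By (\ref{heat}) and Bishop--Gromov, $|\mathcal S+\E\log\rho|\le C(\delta)$. So $[\E\lp\Pi,A\rp]=[\E\kappa]+o(1)$. As $|A|^2\ge2\lp\Pi,A\rp-|\Pi|^2$, inequality (\ref{step1}) gives, for each fixed $\delta$,
\[[\nu]\ge[\E(2\kappa-|\Pi|^2)]+o(1).\]
Let $\Theta=\max\{0,k-2\kappa+|\Pi|^2\}$. It remains to show that, after passing to a subsequence of any given subsequence,
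\begin{equation}\label{goal}
\lim_{\delta\to0}\limsup_{i\to\infty}\,[\E\Theta]=0.
\end{equation}

\noindent\emph{Step 3: the tensor near a regular point.}
By (\ref{heat}), $|\kappa|\le C$ and
\[|P_x(z)|+|q_x(z)|\le C\Gamma_{\tau/2}(x,z)+C\int_0^{\tau/2}(s\tau)^{-1/2}\,\Gamma_s(x,z)\,ds.\]
For small $\delta$ the bound on $\nabla h$ gives $h(z)-h(x)\le C+C\delta\,r(z)^2/T+d(x,z)^2/20\tau$. Therefore
\begin{equation}\label{tail}
|\Pi|+\Theta\le C\exp(C\delta r^2/T),
\end{equation}
and the same bounds justify the use of Fubini's theorem above. Fix $L>1$. For $r(z)\le2L\sqrt T$ they also show that the ranges $s<\epsilon\tau$ and $d(x,z)>\sqrt\tau/\epsilon$ contribute at most $C(L)\sqrt\epsilon$ to $P(z)$ and $q(z)$.

Consider any sequence along which $\delta\to0$, $r(z)\le L\sqrt T$, and $(N,\tau^{-1}g,z)$ converges in $\mathcal X$ to $\R^l$ with $l\ge k$. We claim that the mean of $\Theta$ over $B(z,\sqrt\tau)$ tends to zero. Rescale so that $\tau=1$. Then the oscillation of $h$ on bounded sets tends to zero. For positive times the heat kernels converge locally uniformly, hence so do their time derivatives, and they converge strongly in $H^{1,2}$ as functions of one variable; see~\cite{AHT} and~\cite[Section 2]{AHPT}. So the inner products of their gradients, which are bounded, converge strongly in $L^1$.

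The functions $q$, $\tr P$ and $|P|^2$ are integrals of products of these quantities. After discarding the two ranges above, we see that they converge in $L^1(B(z,1))$ to their Euclidean values. In $\R^l$ we have $\int du\otimes dv=(\rho/2\tau)\,\mathrm{Id}$, so $P=\mathrm{Id}$, $q=1$ and $\kappa=l$. Thus $\kappa\to l$ and
\[|\Pi|^2=|P|^2+2(1-q)\tr P+m(1-q)^2\to l,\]
which proves the claim.

\smallskip\noindent\emph{Step 4: most points are regular.}
Fix a metric on $\mathcal X$. For $(X,d,o)\in\mathcal X$ let $b_\delta(X)$ be the mean over $z\in B(o,L)$ of the distance from $(X,\delta^{-1/2}d,z)$ to the set $\{\R^k,\dots,\R^m\}$. The functions $b_\delta$ are continuous and uniformly bounded. If $\dim X\ge k$, then $b_\delta(X)\to0$ as $\delta\to0$.

Let $\mathbb P_i$ be the distribution of $(N_i,T^{-1}g_i,o_i)$ in $\mathcal X$ under the mean $[\,\cdot\,]$. Along a subsequence it converges weakly to a measure $\mathbb P$. By hypothesis $\mathbb P$ is supported on spaces of dimension at least $k$, so $\lim_{\delta}\lim_i\int b_\delta\,d\mathbb P_i=0$. By (\ref{heat}) and Bishop--Gromov,
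\[\E\big(\Theta\,1_{\{r\le(L-1)\sqrt T\}}\big)\le\frac{C}{V(\sqrt T)}\int_{B(o,L\sqrt T)}\Big(\frac1{\vol B(z,\sqrt\tau)}\int_{B(z,\sqrt\tau)}\Theta\Big)dz.\]
By Step 3 and (\ref{tail}), the mean over $T$ of the right side tends to zero as $i\to\infty$ and then $\delta\to0$. By (\ref{tail}) and (\ref{heat}), the rest of $\E\Theta$ is uniformly small when $L$ is large. This proves (\ref{goal}).
\end{proof}

\section{Gluing long classes}\label{long}

We return to the setting of Theorem~\ref{end}. In the two lemmas below we assume
\begin{equation}\label{star}
\hat a\ne0,\quad\text{and }D_j\text{ has $\bar g$-diameter at most }t_0\text{ for all large }j.
\end{equation}
For integers $a<b$ put $U_{a,b}=E_a\setminus\overline{E_b}$. This open set contains $A_j$ for $a<j<b$. We call $\beta\in H^1(U_{a,b};\R)$ \emph{$\epsilon$-long} if it vanishes on all loops in $U_{a,b}$ of $\bar g$-length at most $\epsilon$, and is nonzero on each $A_j$ with $a<j<b$.

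We use the following fact: a space in $\mathcal X$ of dimension $l\in\{1,2\}$ is a topological $l$-manifold, possibly with boundary. See~\cite{KL} for $l=1$. The case $l=2$ is the theorem of Bru\`e and Deng~\cite{BD}.

\begin{lem}\label{unique}
For each $\epsilon>0$ there is $\ell=\ell(m,t_0,\epsilon)\ge2$ such that, for all large $a$, any two $\epsilon$-long classes on $U_{a,a+\ell}$ are proportional on some $A_j$ with $a<j<a+\ell$.
\end{lem}

\begin{proof}
Otherwise, for each $\ell$ there are a manifold $N_\ell$ satisfying (\ref{star}), an arbitrarily large $a$, and two $\epsilon$-long classes on $U=U_{a,a+\ell}$ that are independent on each $A_j$. By (\ref{star}) we may take $a$ so large that
\[\{e^{a+t_0}<r<e^{a+\ell}\}\subset U,\qquad\{r\ge e^a\}\subset\cE.\]
Let $I_\ell$ be the middle third of $[a,a+\ell]$. We claim that every subsequential limit $X$ of $(N_\ell,e^{-2j_\ell}g,o)$ with $j_\ell\in I_\ell$ has dimension at least $3$. Up to a bounded rescaling, we may take $j_\ell$ to be an integer.

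Suppose $\dim X\le2$. Choose a coordinate neighborhood of $o$ in $X$, and an integer $h$ such that it contains $\{r\le e^{1-h}\}$. Then $\{e^{-1-h}\le r\le e^{1-h}\}$ lies in a compact set $\Omega\subset X\setminus\{o\}$ which in coordinates is an annulus, a half-annulus, or one or two intervals. So $\dim H^1(\Omega;\R)\le1$.

For large $\ell$, a class $\beta$ on $U$ that vanishes on loops of $\bar g$-length at most $\epsilon$ induces a class $\beta^*$ on $\Omega$. Namely, subdivide a loop in $\Omega$ finely, replace the division points by nearby points of $N_\ell$, join these by segments, and evaluate $\beta$. Different choices, and homotopies of the loop, change the resulting cycle by a sum of short loops in $U$. The same procedure in the other direction sends a loop $\gamma$ in $A_{j_\ell-h}$ to a loop $\gamma^*$ in $\Omega$ with $\beta^*(\gamma^*)=\beta(\gamma)$. Hence $\beta$ vanishes on $A_{j_\ell-h}$ if $\beta^*=0$. So the two given classes are dependent on $A_{j_\ell-h}$. This contradiction proves the claim.

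By Proposition~\ref{dim} with $k=3$, there is a $K$ independent of $\ell$ such that $V(t')\ge K^{-1}(t'/t)^{3-\sigma}V(t)$ whenever $t\le t'$ and $\log t,\log t'\in I_\ell$. Indeed, a sequence of failures with $K\to\infty$ would have $t'/t\to\infty$ and growth exponent at most $3-\sigma$. For large $\ell$, Proposition~\ref{hardy} now gives $\hat a=0$, contrary to (\ref{star}).
\end{proof}

\begin{lem}\label{exist}
Let $q$ be a positive integer that divides $\hat a$, and that divides $\theta(\gamma)$ for every loop $\gamma$ far out of $\bar g$-length at most $\epsilon$. Let $\ell\ge2$. If $q>C(m,t_0,\epsilon,\ell)$, then for all large $a$ there is an $(\epsilon/100)$-long class $\beta$ on $U=U_{a,a+\ell}$ with $\xi(\beta)=0$.
\end{lem}

\begin{proof}
Take a maximal $(\epsilon/100)$-separated subset of $U$ for $\bar d$, and let $B_k$ be the balls of $\bar g$-radius $\epsilon/20$ about its points. By (\ref{star}) and (D) there are at most $C$ of them. Let $\mathcal N$ be their nerve. A partition of unity whose $k$th function is positive exactly on $B_k\cap U$ gives a locally $C$-Lipschitz map $\pi\colon U\to\mathcal N$. A loop of length at most $\epsilon/100$ lies in one $B_k$, so $\pi$ sends it into an open star. Hence all classes pulled back from $\mathcal N$ vanish on such loops.

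If $B_k$ meets $B_l$, their union lies in a ball of radius $\epsilon/3$, on which $\theta$ vanishes mod $q$. So sections of the $q$-fold cyclic cover over $B_k$ and $B_l$ differ by a single deck transformation on all of $B_k\cap B_l$. These differences define $\bar c\in H^1(\mathcal N;\Z/q)$ with $\pi^*\bar c=\theta\bmod q$.

There are only finitely many possibilities for $\mathcal N$. So a positive integer $w\le C$ annihilates the torsion of $H^2(\mathcal N;\Z)$. Also, $H^1(\mathcal N;\Z)$ has a basis $c_i$ represented by $C$-Lipschitz maps to $\R/\Z$, and by Lemma~\ref{local} the integers $\xi_i=\xi(\pi^*c_i)$ satisfy $|\xi_i|\le C$.

By the Bockstein sequence, $w\bar c$ is the reduction of an integral class $c$. Put $\beta_0=\pi^*c$. Then $\beta_0-w\theta$ is divisible by $q$ in $H^1(U;\Z)$. As $q$ divides $\hat a$, it also divides $\xi(\beta_0)$. If $\xi(\beta_0)=0$, take $\beta=\beta_0$. If not, some $\xi_i$ is nonzero, and we take
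\[\beta=\xi_i\beta_0-\xi(\beta_0)\,\pi^*c_i.\]
In both cases $\xi(\beta)=0$, and $\beta\equiv w'\theta\bmod q$ with $0<|w'|\le C$. If $q>C$, then (\ref{onto}) shows that $\beta$ is nonzero on each $A_j\subset U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{end}]
We may assume $\hat a\ne0$. Let $\epsilon_1,\mu_1$ be given by Proposition~\ref{div} for $t=1$. Suppose that $S_i$ has $\bar g$-diameter less than $\epsilon_1/3$ for arbitrarily large $i$. Then $S_i$ lies in a ball whose first homology is generated by loops of length less than $\epsilon_1$. By (\ref{onto}), $\hat a$ divides $\mu_1$, and we are done. Otherwise Lemma~\ref{finger} shows that (\ref{star}) holds with $t_0=t_0(m)$.

Let $\epsilon,\mu$ be given by Proposition~\ref{div} for $t=t_0+1$, and put $q=|\hat a|/\gcd(\hat a,\mu)$. The sets $D_j$ cover the end, so $q$ satisfies the divisibility hypotheses of Lemma~\ref{exist}. From now on ``long'' means $(\epsilon/100)$-long. Let $\ell$ be the corresponding number from Lemma~\ref{unique}, and let $C$ be the constant of Lemma~\ref{exist} for $\ell+1$. All these numbers except $q$ depend only on $m$. We show that $q\le C$, which gives $|\hat a|\le\mu C$.

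Suppose $q>C$, and fix a large $a$. We claim that for every $b>a+\ell$ there is a long class $\beta$ on $U_{a,b}$ with $\xi(\beta)=0$. For $b=a+\ell+1$ this is Lemma~\ref{exist}. Given $\beta$ on $U_{a,b}$, that lemma provides a long class $\beta'$ on $U_{b-\ell,b+1}$. By Lemma~\ref{unique}, after multiplying $\beta'$ by a nonzero constant we have $\beta=\beta'$ on some $A_j$ with $b-\ell<j<b$. The open sets $U_{a,j}\cup A_j$ and $A_j\cup U_{j,b+1}$ cover $U_{a,b+1}$ and intersect in $A_j$. By Mayer--Vietoris there is a class on $U_{a,b+1}$ equal to $\beta$ on the first set and to $\beta'$ on the second. Every short loop lies in one of the two sets, so this class is long, and $\xi$ vanishes on it. This proves the claim.

Finally, choose $t_1,j,t_2,b$, in this order, so that
\[A_j\subset Y\times(t_1,t_2)\subset U_{a,b}.\]
On $Y\times(t_1,t_2)$ we have $\beta=s\theta$ for some $s\in\R$. Then $s\hat a=\xi(\beta)=0$, so $s=0$. Thus $\beta$ vanishes on $A_j$, although it is long. This contradiction completes the proof.
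\end{proof}

\section{Products with no nonnegative Ricci curvature}\label{examples}

\begin{proof}[Proof of Corollary~\ref{cor}]
Consider the $D^4$-bundle over $S^4$ with Euler number $1$ and first Pontrjagin class $\pm2(2h-1)$. If $56$ divides $h(h-1)$, its boundary is the standard $S^7$, and adding a disc gives a closed $3$-connected manifold $M_h$; see~\cite{EK}. The signature theorem gives $|\hat A(M_h)|=h(h-1)/56$. The homotopy type of $M_h$ depends only on $h$ mod $12$, and $M_1=\mathbb{HP}^2$.

Take $h\equiv1\bmod168$. For large $h$, Theorem~\ref{main} shows that $M_h\times\R^2$ has no complete metric with $\Ric\ge0$. If $p\ge9$, a homotopy equivalence $\mathbb{HP}^2\to M_h\times D^p$ is homotopic to an embedding into the interior. By the $h$-cobordism theorem, $M_h\times\R^p$ is diffeomorphic to its normal bundle. This is a vector bundle of rank at least $2$ over a closed manifold with $\Ric>0$, so it has a complete metric with $\Ric>0$ by~\cite{Nash,BB}.
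\end{proof}

\begin{ex}
A smooth surface of even degree $k$ in $\mathbb{CP}^3$ is simply connected and spin, with $\hat A=k(k^2-4)/24$. For large even $k$, its product with $\R^2$ has no complete metric with $\Ric\ge0$.
\end{ex}

\begin{ex}\label{psc}
Let $M$ be the connected sum of $k$ copies of $K3$, so that $\hat A(M)=2k$. For large $k$, the manifold $M\times\R^2$ has no complete metric with $\Ric\ge0$. It does have a complete metric of positive scalar curvature. Start with $k$ copies of the product of a Ricci-flat $K3$ and a paraboloid, and join them along planes $\{x\}\times\R^2$. A triangulation of $\R^2$ presents this as three rounds of locally finite, disjoint surgeries, of codimensions $6$, $5$ and $4$. These preserve positive scalar curvature~\cite{GL}, and the metric stays complete if the necks are made long enough.
\end{ex}

\small
\begin{thebibliography}{AHPT}

\bibitem[AHPT]{AHPT} L.~Ambrosio, S.~Honda, J.~W.~Portegies and D.~Tewodrose, \emph{Embedding of $\mathrm{RCD}^*(K,N)$ spaces in $L^2$ via eigenfunctions}, J. Funct. Anal. 280 (2021); arXiv:1812.03712.

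\bibitem[AHT]{AHT} L.~Ambrosio, S.~Honda and D.~Tewodrose, \emph{Short-time behavior of the heat kernel and Weyl's law on $\mathrm{RCD}^*(K,N)$ spaces}, Ann. Global Anal. Geom. 53 (2018), 97--119.

\bibitem[And]{And} M.~Anderson, \emph{On the topology of complete manifolds of nonnegative Ricci curvature}, Topology 29 (1990), 41--55.

\bibitem[Ang]{Ang} N.~Anghel, \emph{On the index of Callias-type operators}, Geom. Funct. Anal. 3 (1993), 431--438.

\bibitem[BW]{BW} I.~Belegradek and G.~Wei, \emph{Metrics of positive Ricci curvature on bundles}, Int. Math. Res. Not. (2004), no.~57, 3079--3096.

\bibitem[BB]{BB} L.~B\'erard-Bergery, \emph{Certains fibr\'es \`a courbure de Ricci positive}, C. R. Acad. Sci. Paris 286 (1978), A929--A931.

\bibitem[Bil]{Bil} Y.~Bilu, \emph{Structure of sets with small sumset}, Ast\'erisque 258 (1999), 77--108.

\bibitem[BGT]{BGT} E.~Breuillard, B.~Green and T.~Tao, \emph{The structure of approximate groups}, Publ. Math. IH\'ES 116 (2012), 115--221.

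\bibitem[BD]{BD} E.~Bru\`e and Q.~Deng, \emph{Topology of two-dimensional collapsed spaces with lower Ricci bounds}, arXiv:2606.19189.

\bibitem[CC1]{CC1} J.~Cheeger and T.~Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996), 189--237.

\bibitem[CC2]{CC2} J.~Cheeger and T.~Colding, \emph{On the structure of spaces with Ricci curvature bounded below I, III}, J. Differential Geom. 46 (1997), 406--480, and 54 (2000), 37--74.

\bibitem[CGH]{CGH} X.~Chen, J.~Ge and F.~Han, \emph{Almost nonnegative Ricci curvature and new vanishing theorems for genera}, Math. Z. 306 (2024), article 44.

\bibitem[CN]{CN} T.~Colding and A.~Naber, \emph{Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of Math. 176 (2012), 1173--1229.

\bibitem[EK]{EK} J.~Eells and N.~Kuiper, \emph{Manifolds which are like projective planes}, Publ. Math. IH\'ES 14 (1962), 5--46.

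\bibitem[Gal]{Gal} S.~Gallot, \emph{In\'egalit\'es isop\'erim\'etriques, courbure de Ricci et invariants g\'eom\'etriques II}, C. R. Acad. Sci. Paris 296 (1983), 365--368.

\bibitem[Ge]{Ge} J.~Ge, \emph{Heat kernel geometry and Gromov's volume growth conjecture}, arXiv:2608.13553.

\bibitem[Gro]{Gro} M.~Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982), 5--99.

\bibitem[GL]{GL} M.~Gromov and H.~B.~Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980), 423--434.

\bibitem[KL]{KL} Y.~Kitabeppu and S.~Lakzian, \emph{Characterization of low dimensional $\mathrm{RCD}^*(K,N)$ spaces}, Anal. Geom. Metr. Spaces 4 (2016), 187--215.

\bibitem[Kot]{Kot} B.~Kotschwar, \emph{Hamilton's gradient estimate for the heat kernel on complete manifolds}, Proc. Amer. Math. Soc. 135 (2007), 3013--3019.

\bibitem[Li]{Li} P.~Li, \emph{On the Sobolev constant and the $p$-spectrum of a compact Riemannian manifold}, Ann. Sci. \'Ecole Norm. Sup. 13 (1980), 451--468.

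\bibitem[LY]{LY} P.~Li and S.-T.~Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986), 153--201.

\bibitem[Nas]{Nash} J.~Nash, \emph{Positive Ricci curvature on fibre bundles}, J. Differential Geom. 14 (1979), 241--254.

\bibitem[NPZ]{NPZ} D.~Navarro, J.~Pan and X.~Zhu, \emph{Nonnegative Ricci curvature and virtual abelianness in dimensions less than $12$}, arXiv:2606.27724.

\bibitem[Ni]{Ni} L.~Ni, \emph{The entropy formula for linear heat equation}, J. Geom. Anal. 14 (2004), 87--100; addenda, 369--374.

\bibitem[SC]{SC} L.~Saloff-Coste, \emph{Uniformly elliptic operators on Riemannian manifolds}, J. Differential Geom. 36 (1992), 417--450.

\bibitem[Wei]{Wei} G.~Wei, \emph{Examples of complete manifolds of positive Ricci curvature with nilpotent isometry groups}, Bull. Amer. Math. Soc. 19 (1988), 311--313.

\bibitem[Ye]{Ye} Z.~Ye, \emph{Volume growth and asymptotic cones of manifolds with nonnegative Ricci curvature}, arXiv:2510.06765.

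\bibitem[Zei]{Zei} R.~Zeidler, \emph{Band width estimates via the Dirac operator}, J. Differential Geom. 122 (2022), 155--183.

\end{thebibliography}
\end{document}
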